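\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Oh}{\widehat{\cO}}
\newcommand{\OC}{\cO\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sX}{\mathsf{X}}
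\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\mathrm{la}}
\newcommand{\HT}{\mathrm{HT}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\mom}{mom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Spherical varieties and explicit reciprocity laws}
\author{Claude}
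\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an explicit reciprocity law for the $p$-adic families of cycle classes attached to spherical pairs of compact Shimura varieties, in any dimension. At weights lying just outside the range where the family comes from algebraic cycles, the leading term of its dual exponential is a period in coherent cohomology. For the diagonal cycles on $U(n) \times U(n+1)$ this period is a square root of a central $L$-value, and we deduce that the family is non-torsion when that value is non-zero.
\end{abstract}

\maketitle

\section{Introduction}

Loeffler \cite{Loe} attached a norm-compatible family of cohomology classes to any pair of reductive groups satisfying an open-orbit condition. Loeffler, Rockwood and Zerbes \cite{LRZ} showed that this one family interpolates the classes of every weight for which a branching law holds. The purpose of such an interpolation is to reach the \emph{other} weights, where there is no cycle, and where the family is expected to see critical $L$-values. A formula of this kind is called an explicit reciprocity law. For families of cycles these have been proved one pair of groups at a time, in small rank; see Remark \ref{rmk:earlier}.

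Here we prove a reciprocity law for a general pair of compact Shimura varieties $\iota: Y \to X$ with $\dim X = 2 \dim Y + 1$. Our main result, Theorem \ref{thm:main}, concerns the specialisation $z$ of the family at a weight one step outside the branching range. It states that
\[ \langle \exp^* z, \eta \rangle = \pm \int_Y \beta^\vee(\iota^* \eta) \]
for ordinary coherent classes $\eta$, where $\beta^\vee$ is a canonical map of automorphic vector bundles. For $U(n) \times U(n+1)$ and any $n$, it follows that the diagonal-cycle family detects the non-vanishing of central Rankin--Selberg $L$-values (Theorem \ref{thm:ggp}). Lai and Skinner \cite{LS} raised the problem of finding a reciprocity law for these cycles.

The proof differentiates with respect to the weight in two ways. In Lie algebra homology, the derivative of $\beta$ is the chain which defines the family (\S\ref{sect:lie}). In Galois cohomology, the derivative of $\eta$ is $\eta$ times the logarithm of the cyclotomic character (\S\ref{sect:erl}). Geometric Sen theory provides a pairing for which the two derivatives are adjoint (\S\ref{sect:ht}). No integral models or $p$-adic $L$-functions are needed. We do not treat non-compact Shimura varieties or Eisenstein classes, and we compute only the image of $\exp^* z$ in $\operatorname{gr}^0$.

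\section{Families of cycle classes}

\subsection{Setup}\label{sect:setup}

We fix a prime $p$, an isomorphism $\mathbf{C} \cong \Cp$, and the following data.

\begin{itemize}
\item $\cH \hookrightarrow \cG$ is an embedding of connected reductive groups over $\QQ$, underlying a morphism of Shimura data of abelian type. Both groups are anisotropic modulo centre and satisfy Milne's axiom (SV5). The Shimura varieties have dimensions $e$ and $d = 2e+1$, and we put $c = e+1$. We write $k$ for the reflex field of $\cH$.

\item $H \subset G$ are reductive models over $\Zp$, and $B = TN$, $\bar B = T \bar N$ are opposite Borel subgroups of $G$ such that the product map $\bar B \times H \to G$ is smooth. This is the open-orbit condition of \cite[\S 3.1]{LRZ}, with the element $u$ absorbed into the choice of Borel.

\item The generic fibre of $S = H \cap \bar B$ is of multiplicative type. We choose a subtorus $T^0 \subset T$ containing the image of $S$, and put $\fS = T(\Zp)/T^0(\Zp)$.

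\item $E \subset \Cp$ is a finite extension of $\Qp$ containing $k$ and splitting $G$ and $H$, which we enlarge when necessary. It is both our base field and our coefficient field. We write $O$ for its ring of integers, $\Gamma$ for its absolute Galois group, and $\chi$ for the cyclotomic character.

\item $K^p$ is a neat tame level for $\cG$. For $\cH$ we use its intersection with $\cH(\mathbf{A}_{\mathrm f}^p)$.
\end{itemize}

Let $\tau$ be the image of $p$ under a strictly dominant cocharacter of $T$. For $r \ge 1$ put
\[ N_r = \tau^r N(\Zp) \tau^{-r}, \qquad T_r = \{t \in T(\Zp) : t \bmod p^r \in T^0\}, \qquad U_r = \bar N(\Zp) T_r N_r. \]
We fix any $r$, and write $U = U_r$ and $U_H = H(\Zp) \cap U$. Hensel's lemma gives $U = (\bar B \cap U) U_H$. Let $\iota: Y \to X$ be the finite map between the Shimura varieties over $E$ of levels $U_H$ and $U$, and let $\bar X$ be the base change of $X$ to $\bar E$. We write $\tr$ for \'etale trace maps and $\int$ for coherent ones.

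Throughout, $\pm$ denotes a sign depending only on $e$ and on standard conventions.

\subsection{Coefficient modules}

Let $\lambda$ be a dominant weight which is trivial on $T^0$. We need three spaces of $E$-valued functions satisfying $\phi(\bar b g) = \lambda(\bar b)\phi(g)$ for $\bar b \in \bar B$:
\[ V \subset I \subset A. \]
Here $V$ consists of the regular functions on $G$, $I$ of the regular functions on the open set $\bar B H$, and $A$ of the continuous functions on $U$. So $V$ is the irreducible representation of highest weight $\lambda$. The space $I$ is a $\fg$-module with an algebraic action of $H$, and it contains an $H$-invariant vector
\[ f(\bar b h) = \lambda(\bar b). \]
The weight $\lambda$ is \emph{admissible}, in the sense of \cite{LRZ}, if and only if $f \in V$.

Restriction identifies $A$ with the continuous functions on $N_r$, and the highest-weight vector with the constant function $1$. Let $A^0$ be the unit ball and $V^0 = V \cap A^0$. We let $\tau^{-1}$ act on both by $(\tau^{-1}\phi)(n) = \phi(\tau n \tau^{-1})$; this is the normalised action of \cite[\S 2.3]{LRZ}. Let $D^0 = \Hom(A^0, O)$, a profinite module of measures, and let $D = D^0[1/p]$.

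We obtain a Hecke operator $\cT' = [U \tau^{-1} U]$ on cohomology with coefficients in $V$, and its transpose $\cT$ for coefficients in $V^\vee$ or $D$. Let $e_B'$ and $e_B$ be the corresponding ordinary idempotents.

\subsection{Specialisations}

Let $\xi$ be the Iwasawa cohomology class $\xi_{G,\infty}$ of \cite[\S\S 4.3, 5.2]{LRZ} obtained from the identity class for $H$. It lies in a finitely generated $O[[\fS]]$-module. We define $z^\lambda \in e_B' H^{2c}(X, V(c))$ by
\[ [\tau^r]_*\, z^\lambda = (\cT')^r \mom^\lambda(\xi), \]
where the moment is taken at level $\tau^{-r} U \tau^r$ and restricted to $E$. If $\lambda$ is admissible, then $z^\lambda = e_B' \iota_*(f)$ is a cycle class, by \cite[Theorem 5.2.3]{LRZ}.

For general $\lambda$ it is only a limit of cycle classes. For $s \ge r$, let $Y_s$ be the Shimura variety of level $H \cap U_s$, and let $j_s : Y_s \to X$ be its translate by $\tau^{s-r}$. The function $1$ is a section of $j_s^*(V^0/p^s)$, and the definition of the moment map amounts to
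\begin{equation}\label{eq:moment}
(\cT')^{s-r} z^\lambda \equiv e_B'\, j_{s*}(1) \pmod{p^s}.
\end{equation}

\begin{proposition}\label{prop:moment}
Let $W$ be a finite-dimensional continuous representation of $\Gamma$.
\begin{enumerate}[(i)]
\item The map $D \to V^\vee$, written $x \mapsto \bar x$, induces isomorphisms on $e_B H^*(\bar X, -)$ and on $e_B H^*(X, - \otimes W)$.
\item For $x \in e_B H^d(X, D(e) \otimes W)$, we have $\tr_X(\bar x \cup z^\lambda) = \tr_Y f(\iota^* x)$ in $H^1(E, W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\phi \in A^0$, the functions $\tau^{-n}\phi$ converge uniformly to a constant. So $\cT$ is topologically nilpotent on the cohomology of the kernel of $D^0 \to (V^0)^\vee$, which gives (i).

For (ii), we may choose a lattice in $W$ and suppose $x$ integral. Write $x = \cT^{s-r} x_s$, with $x_s$ integral and ordinary. The operator $\cT^{s-r}$ is translation by $\tau^{s-r}$ followed by the trace from level $U' = \bar N(\Zp) T_r N_s$. The group $U_H$ is transitive on $U/U'$, and $U_H \cap U' = H \cap U_s$ by the choice of $T^0$. So the pullback to $Y$ of the cover of level $U'$ is $Y_s$, as in \cite[\S 4.5]{Loe}. Therefore
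\[ \tr_Y f(\iota^* x) = \tr_{Y_s} (\tau^{r-s} f)(j_s^* x_s). \]
By Hensel's lemma $f \equiv 1 \bmod p^s$ on $N_s$, so $\tau^{r-s} f \equiv 1 \bmod p^s$. By \eqref{eq:moment}, the right-hand side is thus congruent to $\tr_X(\bar x_s \cup (\cT')^{s-r} z^\lambda) = \tr_X(\bar x \cup z^\lambda)$. Now let $s \to \infty$.
\end{proof}

\section{Branching laws for Lie algebra homology}\label{sect:lie}

This section is purely algebraic, and in the proofs we extend scalars to $\bar E$.

\subsection{Flag varieties}

Let $\mu: \Gm \to H$ be a Hodge cocharacter. Let $P_G = M_G R_G$ and $P_H = M_H R_H$ be the associated parabolics, with $M$ the centraliser of $\mu$ and $R$ the unipotent radical. The Lie algebras $\fr_G \supset \fr_H$ of the radicals are abelian, of dimensions $d$ and $e$, and have weight $1$ for $\mu$. Replacing $\mu$ by its inverse if necessary, we take these parabolics to be the stabilisers of the Hodge--Tate filtration.

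Let $\cF$ be the Borel flag variety of $G$, and $L$ the line bundle with $H^0(\cF, L) = V$. The open $H$-orbit $\cF^\circ \cong H/S$ is affine, and $I = H^0(\cF^\circ, L)$.

Let $C_w$ run over the $P_G$-orbits in $\cF$. The $\mu$-fixed points in $C_w$ form a copy $\cF_w$ of the flag variety of $M_G$. There is a projection $C_w \to \cF_w$ whose fibres are the $R_G$-orbits. These are affine spaces, of dimension $\ell(w)$ say, and $C_w$ has codimension $d - \ell(w)$. The stabilisers of points form a subbundle $\fs \subset \fr_G$ on $\cF_w$, and we put
\[ \cE_w = \det(\fr_G/\fs) \otimes L|_{\cF_w}, \qquad V_w = H^0(\cF_w, \cE_w). \]
Kostant's theorem \cite{Kos} says that evaluation gives an isomorphism
\[ H_i(\fr_G, V) \cong \bigoplus_{\ell(w) = i} V_w, \]
the summands being distinct irreducible representations of $M_G$.

Let $m_w(\lambda)$ be the weight of $\mu$ on $L|_{\cF_w}$; it is linear in $\lambda$. Then $\mu$ has weight $\ell(w) + m_w(\lambda)$ on $V_w$. We define
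\[ s_w(\lambda) = \ell(w) + m_w(\lambda) - e. \]

\subsection{Walls}

\begin{definition}
A \emph{wall} is an index $w$ such that $\ell(w) = c$ and $C_w$ meets $\cF^\circ$. The weight $\lambda$ is \emph{$w$-admissible} if $\Hom_{M_H}(\det \fr_H, V_w) \ne 0$, and $s_{w'}(\lambda) \ne 0$ for every $w' \neq w$.
\end{definition}

The first condition is a branching law for the Levi subgroups. It forces $s_w(\lambda) = 0$, that is, $m_w(\lambda) = -1$. The second is a genericity condition. For the rest of this section, $w$ is a wall and $\lambda$ is $w$-admissible.

\begin{lemma}\label{lem:geometry}
The set $Z_w = C_w \cap \cF^\circ$ is a single $P_H$-orbit, and its image $\cF_w^\circ \subset \cF_w$ is an affine open $M_H$-orbit. For $b \in \cF_w^\circ$, the orbit $R_H b$ is a hyperplane $t = 0$ in the affine space $R_G b$, and the fibre $Z_b$ of $Z_w$ over $b$ is its complement. On $Z_b$ we have $f = t^{-1} \sigma$, for an $R_G$-invariant trivialisation $\sigma$ of $L$.
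\end{lemma}

\begin{proof}
Every $P_H$-orbit in $\cF^\circ$ has codimension at most $\dim H/P_H = e$. Since $Z_w$ is irreducible of codimension $e$, it is a single orbit.

The group $R_H \mu(\Gm)$ has dimension $c$ and acts on $Z_b$. The stabiliser of a point is diagonalisable, so it meets $R_H$ trivially. If it were infinite, it would contain an $R_H$-conjugate of $\mu(\Gm)$, so $b$ would lie in $\cF^\circ$. Then $f(b)$ would be a non-zero $\mu$-invariant vector, contradicting $m_w(\lambda) = -1$. So all orbits in $Z_b$ are open, and there is only one.

Now $R_H$ acts on $R_G b$ by translations and $\mu$ acts by dilations. This gives the description of $Z_b$. It also gives the formula for $f$, since $f$ and $t^{-1}\sigma$ are both invariant under $R_H \mu(\Gm)$. Finally, the stabiliser of $b$ in $M_H$ is generated by the central torus $\mu(\Gm)$ and the image of the stabiliser in $P_H$ of a point of $Z_b$. It is therefore diagonalisable, and $\cF_w^\circ$ is affine.
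\end{proof}

In particular $f$ has a pole, so $\lambda$ is not admissible.

Choose a basis $\sX_1, \dots, \sX_e$ of $\fr_H$, and $\sX_0 \in \fr_G$ with $\sX_0 t = 1$. A non-zero element of $\Hom_{M_H}(\det \fr_H, V_w)$ is an invariant section of a line bundle on $\cF_w$, so it does not vanish on the open orbit. We may therefore normalise it as follows.

\begin{definition}
Let $\beta : \det \fr_H \to V_w$ be the unique $M_H$-equivariant map which sends $\sX_1 \wedge \dots \wedge \sX_e$ to a section with value $\sX_0 \wedge \dots \wedge \sX_e \otimes \sigma$ at $b$.
\end{definition}

This is independent of the choices of $b$, $t$ and the $\sX_i$.

\subsection{A boundary map}

For any $\fg$-module $I'$ with a compatible algebraic action of $H$, consider the Koszul complex
\[ K_\bullet(I') = \Hom_{M_H}\big(\det \fr_H, \textstyle\bigwedge^\bullet \fr_G \otimes I'\big). \]
As $M_H$ is reductive, $\beta$ is a class in $H_c(K_\bullet(V))$, and we use the same letter for its image in $H_c(K_\bullet(I))$. The invariant vector $f$ gives a cycle
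\[ \alpha_f \in K_e(I), \qquad \alpha_f(\omega) = \omega \otimes f. \]

We now deform $\lambda$ to $(1 + \eps)\lambda$, where $\eps^2 = 0$. Let $I_\eps = I \otimes E[\eps]$, with $\sX \in \fg$ acting by $\phi \mapsto \sX \phi + \eps (\sX f / f) \phi$. One should think of it as $f^\eps I$. The sequence $0 \to I \to I_\eps \to I \to 0$ has a boundary map $\delta : H_c(K_\bullet(I)) \to H_e(K_\bullet(I))$.

\begin{proposition}\label{prop:boundary}
We have $\delta \beta = \pm \alpha_f$ in $H_e(K_\bullet(I))$.
\end{proposition}

When $e = 0$, this is the identity $\partial_t(t^\eps) = \eps t^{\eps - 1}$. In general we reduce to that identity by the following lemma.

\begin{lemma}\label{lem:dim}
The space $H_e(K_\bullet(I))$ has dimension at most one.
\end{lemma}

\begin{proof}
Since $\cF^\circ$ is affine, $H_\bullet(\fr_G, I)$ is the hypercohomology of $\bigwedge^\bullet \fr_G \otimes L$ on $\cF^\circ$. We stratify $\cF^\circ$ by the sets $Z = C_{w'} \cap \cF^\circ$. A stratum of codimension $q$ contributes the hypercohomology of
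\begin{equation}\label{eq:stratum}
\textstyle\bigwedge^\bullet \fr_G \otimes \mathcal{H}^q_Z(L)[-q],
\end{equation}
where $\mathcal{H}^q_Z$ is the local cohomology sheaf.

The normal bundle $\cN$ of $C_{w'}$ is a quotient of $\fg/\fp_G$, on which $R_G$ acts trivially, and it is the pullback of $\fs^\vee$. Filter $\mathcal{H}^q_Z(L)$ by order of pole, with graded pieces $L \otimes \det \cN \otimes \Sym^n \cN$, and filter $\bigwedge^\bullet \fr_G$ by powers of $\fs$. The Koszul complex of $\fr_G/\fs$ is the de Rham complex along the $R_G$-orbits, twisted by $\det(\fr_G/\fs)$. So the graded pieces of \eqref{eq:stratum} are shifts of
\[ \Omega^\bullet_{Z/\cF_{w'}} \otimes \cE_{w'} \otimes \textstyle\bigwedge^j \fs^\vee \otimes \Sym^n \fs^\vee \qquad (j, n \ge 0). \]
In the piece $j = n = 0$, the $i$-forms are in homological degree $\ell(w') - i$.

We claim that only this piece contributes. Choose a point of $\cF_{w'}$ and a maximal torus of $M_G$ fixing it, and call a root positive if it does not occur in the stabiliser of the point. Let $\rho'$ be half the sum of the positive roots of $M_G$ and the roots of $\fr_G^\vee$. Let $\zeta_0$ be the weight of $\cE_{w'}$ at the point. Then $\zeta_0 + \rho'$ is the dominant conjugate of $\lambda + \rho$, where $\rho$ is the usual half-sum. The other pieces are filtered by $M_G$-equivariant line bundles of weights $\zeta$ obtained by adding at least one positive root to $\zeta_0$. For these, $|\zeta + \rho'| > |\lambda + \rho|$.

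Let $\square$ be the Harish-Chandra projection of the Casimir element of $\fg$ to the centre of the enveloping algebra of $\operatorname{Lie} M_G$. This Lie algebra preserves all our filtrations. On relative de Rham cohomology twisted by the line bundle of weight $\zeta$, it acts through the Gauss--Manin connection, hence through differential operators on that line bundle. So $\square$ acts there by $|\zeta + \rho'|^2 - |\rho|^2$. By the Casselman--Osborne theorem \cite{CO}, it acts on the homology sheaves of \eqref{eq:stratum} by $|\lambda + \rho|^2 - |\rho|^2$. Taking generalised eigenspaces proves the claim.

It follows that $\mu$ acts on the contribution of $Z$ with weight $e + s_{w'}(\lambda)$. Since $\det \fr_H$ has weight $e$, only $w' = w$ contributes to the homology of $K_\bullet(I)$. Hence
\[ H_e(K_\bullet(I)) \cong \Hom_{M_H}\big(\det \fr_H, \mathbb{H}^1(Z_w, \Omega^\bullet_{Z_w/\cF_w} \otimes \cE_w)\big). \]
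By Lemma \ref{lem:geometry}, $Z_w$ is a homogeneous fibration with fibre $\mathbf{A}^e \times \Gm$ over the affine variety $\cF_w^\circ$. So this $\mathbb{H}^1$ is the space of sections of an equivariant line bundle on a single $M_H$-orbit, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
Evaluate a chain on $\sX_1 \wedge \dots \wedge \sX_e$, restrict it to $Z_b$, project $\fr_G$ to $\fr_G/\fs$, and contract with the volume form dual to $\sX_0 \wedge \dots \wedge \sX_e \otimes \sigma$. Up to signs, this is a map of complexes
\[ K_i(I) \longrightarrow \Omega^{c-i}(Z_b). \]
It sends $\alpha_f$ to $\pm dt/t$, which is not exact. By Lemma \ref{lem:dim}, the map is therefore injective on $H_e$.

A cycle representing $\beta$ in $K_c(V)$ is sent to a closed $0$-form on $R_G b$, which is the constant $1$ by our normalisation. The boundary $\delta \beta$ is the contraction of $\beta$ with $\sX \mapsto \sX f/f$. So it is sent to $\pm d\log(f/\sigma) = \pm dt/t$ as well.
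\end{proof}

\section{Hodge--Tate periods}\label{sect:ht}

\subsection{Recollections}

Let $\nu$ be the projection from the pro-\'etale site of $X_{\Cp}$ to its analytic site. All sheaves and maps below are $\Gamma$-equivariant. We regard $\Gamma$ as a \emph{discrete} group, and put
\[ \mathbb{H}^n(-) = H^n\big(\Gamma, R\Gamma(X_{\Cp}, -)\big). \]
Continuous cohomology of $X$ maps naturally to these groups. The continuous cohomology group $H^1(E, \Cp) = E \cdot \log \chi$ injects into $H^1(\Gamma, \Cp)$, as the two have the same coboundaries.

The $U$-torsor $\tilde X \to X_{\Cp}$ has a Hodge--Tate period map to $G/P_G$, compatible with the one for $Y$. Pulling back equivariant bundles attaches an $\Oh$-module $\underline{Q}$ to each algebraic representation $Q$ of $P_G$, possibly infinite-dimensional. For a representation $Q$ of $M_G$, let $[Q]$ be the automorphic vector bundle on $X_{\Cp}$, with a Tate twist by $m$ on the part of $\mu$-weight $m$.

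We use the following results of Rodr\'iguez Camargo \cite{RC}, which for modular curves are due to Pan \cite{Pan}. See Theorems 1.1.4, 1.1.8 and 1.1.9 of \cite{RC}, and their proofs in \S\S 4--6 there.

\begin{enumerate}[(a)]
\item If $Q$ is a representation of $G$, then $\underline{Q} = Q \otimes \Oh$. If $R_G$ acts trivially on $Q$, then $\underline{Q} = [Q] \otimes \Oh$. The Kodaira--Spencer map identifies $\Omega^1$ with $[\fr_G^\vee](1)$.

\item The sheaf attached to $\cO(P_G/M_G)$ is the period sheaf $\OC$, compatibly with the Poincar\'e lemma.

\item Let $\cC$ be the sheaf of locally analytic functions $U \to \Oh$, descended along $\tilde X$ by left translation. Then $R^i \nu_* \cC = 0$ for $i > 0$. The sheaf $\cO_X^{\la} = \nu_* \cC$ consists of the locally analytic functions on $\tilde X$, and $\fg$ acts on it by right translation on $\cC$.

\item The subbundle of $\fg \otimes \cO_{G/P_G}$ attached to $\fr_G$ annihilates $\cO_X^{\la}$.
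\end{enumerate}

We have $R\nu_* \OC = \cO_{X_{\Cp}}$ by \cite[Theorem 2.1]{LZ}. So if $Q \to J^\bullet$ is an injective resolution of $P_G$-modules, (b) gives
\[ R\nu_* \underline{Q} = [(J^\bullet)^{R_G}], \qquad R^i \nu_* \underline{Q} = [H^i(\fr_G, Q)]. \]
Complexes of $M_G$-modules split, so we obtain projections $\HT^i : R\nu_* \underline{Q} \to [H^i(\fr_G, Q)][-i]$. For $Q = V^\vee$ they give the usual Hodge--Tate decomposition
\begin{equation}\label{eq:HT}
H^n(\bar X, V^\vee(e)) \otimes_E \Cp = \bigoplus_{w'} H^{n - \ell(w')}(X, \cV_{w'}^\vee) \otimes_E \Cp(-s_{w'}(\lambda)),
\end{equation}
where $\cV_{w'}$ is the automorphic bundle over $E$ attached to $V_{w'}$.

We also put $\underline{Q}^{\la} = \nu_*(\underline{Q} \otimes \cC)$. By (a), (c) and d\'evissage, $\underline{Q} \otimes \cC$ has no higher direct images. We use the same notation on $Y$, with $\cC_H$ in place of $\cC$.

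\subsection{A pairing}

A \emph{coefficient pair} $(A', I')$ consists of a Banach representation $A'$ of $U$, a $\fg$-module $I'$ with a compatible algebraic action of $H$, and a $\fg$-linear map from $I'$ to the locally analytic vectors of $A'$. We write $\cD(A')$ for the sheaf $\Hom_{\mathrm{cont}}(A', \Oh)$.

\begin{proposition}\label{prop:pairing}
For each coefficient pair there is a morphism
\[ R\Gamma(X_{\Cp}, \cD(A'))(e) \otimes K_\bullet(I') \longrightarrow \Cp[-e] \]
in the derived category of semilinear $\Gamma$-modules, and hence there are pairings
\[ \{-,-\} : \mathbb{H}^n(\cD(A')(e)) \times H_i(K_\bullet(I')) \longrightarrow H^{n-i-e}(\Gamma, \Cp), \]
with the following properties.
\begin{enumerate}[(i)]
\item They are natural in $(A', I')$ and linear over $H^*(\Gamma, \Cp)$. For a short exact sequence of pairs, the two boundary maps are adjoint up to sign.
\item If $A' = I' = V$, and $\gamma : \det \fr_H \to H_i(\fr_G, V)$ is $M_H$-equivariant, then $\{x, \gamma\} = \pm \int_Y \gamma^\vee(\iota^* \HT^i x)$.
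\item If $(A', I') = (A, I)$, then $\{x, \alpha_f\} = \pm \tr_Y f(\iota^* x)$.
\end{enumerate}
\end{proposition}

We first give the algebraic part of the construction. Let $\cR = \cO(H/M_H)$, and let $\fr^0 = \Ind_{M_H}^H \fr_G$. This is an $H$-stable abelian Lie subalgebra of $\fg \otimes \cR$.

\begin{lemma}\label{lem:chain}
Let $\mathfrak{N}$ be a $\fg$-module. Let $\mathfrak{N}'$ be an $\cR$-module with an $\cR$-linear action of $\fr^0$ and an action of $\fh$ compatible with both. Suppose $\res : \mathfrak{N} \to \mathfrak{N}'$ is $\fh$-linear, and that
\begin{equation}\label{eq:compat}
\sZ \cdot \res(n) = \textstyle\sum_a g_a \res(\sX_a n) \qquad \text{for all } \sZ = \sum_a \sX_a \otimes g_a \in \fr^0.
\end{equation}
Then there is a map of Chevalley--Eilenberg complexes
\[ \Phi : C^\bullet(\fg, \mathfrak{N}) \to C^\bullet\big(\fh, \Hom_\cR(\textstyle\bigwedge^\bullet \fr^0, \mathfrak{N}')\big), \]
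given by $(\Phi\varphi)(\sY_1, \dots, \sY_j)(\sZ_1, \dots, \sZ_i) = \res \varphi(\sY_1, \dots, \sY_j, \sZ_1, \dots, \sZ_i)$, extended $\cR$-linearly in the $\sZ$'s.
\end{lemma}

\begin{proof}
Expand $d\varphi$ on the $\sY$'s and $\sZ$'s. The brackets $[\sZ, \sZ']$ vanish. By \eqref{eq:compat}, the terms in which some $\sZ$ acts on a value of $\varphi$ give the differential for $\fr^0$. The remaining terms give the differential for $\fh$. Indeed, for $\sZ = \sum \sX_a \otimes g_a$ we have
\[ \sY \cdot \big(\Phi\varphi(\sZ)\big) - \Phi\varphi(\sY \cdot \sZ) = \textstyle\sum_a g_a \res\big(\sY \varphi(\sX_a) - \varphi([\sY, \sX_a])\big), \]
since the terms involving $\sY g_a$ cancel, and the same cancellation occurs for several $\sZ$'s.
\end{proof}

\subsection{Construction of the pairing}

There are three steps.

\subsubsection*{Matrix coefficients}
Sending $x \in \cD(A')$ and $\phi \in I'$ to the function $g \mapsto x(g\phi)$ defines a map $\cD(A') \to \Hom_\fg(I', \cC)$. By (c), we obtain
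\[ R\Gamma(X_{\Cp}, \cD(A')) \longrightarrow C^\bullet\big(\fg, \Hom(I', R\Gamma(X_{\Cp}, \cO_X^{\la}))\big). \]
No topology on $I'$ is involved. We compute the cohomology of sheaves on the analytic sites by Godement resolutions, which are functorial and exact.

\subsubsection*{Restriction to $Y$}
The ring $\cR$ consists of the global sections of the bundle on $H/P_H$ attached to $\cO(P_H/M_H)$. So by (b), $\OC_Y^{\la}$ is an $\cR$-algebra. Restriction gives a map $\cO_X^{\la} \to \iota_* \OC_Y^{\la}$, and by (d) we have $\sum g_a \res(\sX_a n) = 0$ for every $\sum \sX_a \otimes g_a \in \fr^0$ and every section $n$ of $\cO_X^{\la}$. The same identity holds on the Godement resolutions.

We apply Lemma \ref{lem:chain} to $\Hom(I', -)$ of these resolutions, with $\fr^0$ acting on the target through $I'$.

Let $\cS$ be the sheaf on $Y$ attached to $\Ind_{M_H}^{P_H} \det \fr_H^\vee$. By Frobenius reciprocity, an element of $K_i(I')$ is an $H$-invariant element of
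\[ \textstyle\bigwedge^i_\cR \fr^0 \otimes_\cR \big(I' \otimes \Ind_{M_H}^H \det \fr_H^\vee\big). \]
Evaluation on it is an $\fh$-linear map from $\Hom_\cR(\bigwedge^i \fr^0, \Hom(I', \OC_Y^{\la}))$ to $\cS^{\la}$, and these maps respect the Koszul differentials. So we arrive in the complex
\[ \Hom^\bullet\big(K_\bullet(I'), R\Gamma(Y_{\Cp}, C^\bullet(\fh, \cS^{\la}))\big). \]

\subsubsection*{Descent}
By the Poincar\'e lemma on $U_H$, the complex $C^\bullet(\fh, \cC_H)$ resolves the sheaf of locally constant functions $U_H \to \Oh$. Averaging over $U_H$ maps this sheaf to $\Oh$. Hence we have a morphism
\[ C^\bullet(\fh, \cS^{\la}) \longrightarrow R\nu_* C^\bullet(\fh, \cS \otimes \cC_H) \longrightarrow R\nu_* \cS = \Omega^e_Y(-e), \]
which is the identity on sections of $\nu_* \cS$, placed in degree $0$. Composing with $\int_Y$ completes the construction.

\subsection{Proof of Proposition \ref{prop:pairing}}

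Each step is induced by a natural map between complexes which are exact functors of $(A', I')$. This gives (i).

For (ii), note that the three steps make sense for any $P_G$-module $Q$. We start from the inclusion $\underline{Q} \to \underline{Q} \otimes \cC$ of the constants, and apply Lemma \ref{lem:chain} to $\underline{Q}^{\la} \to \iota_*(\iota^* \underline{Q} \otimes \OC_Y)^{\la}$. Here $\fr^0$ acts on the target through its action on $Q$, and \eqref{eq:compat} follows from (d) and the Leibniz rule. Averaging over $U_H$ then gives a morphism
\[ R\nu_* \underline{Q} \longrightarrow \iota_* \iota^* [C^\bullet(\fr_G, Q)], \]
which is functorial in $Q$ and extends to complexes. For $Q = V^\vee$, composing it with $\gamma^\vee$ and $\int_Y$ gives $\{-, \gamma\}$.

To compute this morphism, replace $Q$ by an injective resolution $J^\bullet$. Then $R\nu_* \underline{J}^\bullet = [(J^\bullet)^{R_G}]$ consists of $U$-invariant sections, which are $0$-cochains. On these the morphism is visibly restriction to $Y$, composed with the inclusion $(J^\bullet)^{R_G} \to C^\bullet(\fr_G, J^\bullet)$. This inclusion is the quasi-isomorphism which identifies $R_G$-cohomology with $\fr_G$-cohomology, and so defines $\HT^i$. This proves (ii), as an equality of morphisms in the derived category.

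For (iii), the chain $\alpha_f$ involves only $f$ and directions in $\fh$. Restricting cochains from $\fg$ to $\fh$ therefore gives $\{x, \alpha_f\} = \{f(\iota^* x), \alpha_1\}$, where the second pairing is formed for the groups $H \subseteq H$ and trivial coefficients. (The construction did not use the value of $d$.) By (ii) for these groups, this equals $\pm \int_Y \HT^e f(\iota^* x)$. Finally, $\int_Y \circ \HT^e$ and $\tr_Y$ are morphisms $R\Gamma(Y_{\Cp}, \Oh)(e) \to \Cp[-2e]$, so they are determined by their effect on the top cohomology. There they agree up to sign, since the comparison isomorphism respects traces \cite{LLZ}. \qed

\section{The explicit reciprocity law}\label{sect:erl}

\subsection{Varying the weight}

Let $w$ be a wall and $\lambda$ a $w$-admissible weight. Let $\fm$ be an $E$-valued system of eigenvalues for $\cT$ and the unramified Hecke operators away from $p$, such that the eigenvalue of $\cT$ is a unit. A subscript $\fm$ denotes the generalised eigenspace, inside the image of $e_B$.

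\begin{assumption}\label{ass:middle}
We have $H^j(\bar X, V^\vee)_\fm = 0$ for $j \ne d$.
\end{assumption}

This is automatic if $\lambda$ is regular on the non-compact factors of $\cG(\mathbf{R})$, by \cite{VZ}. Put
\[ \bH = H^d(\bar X, V^\vee(e))_\fm = H^d(\bar X, D(e))_\fm, \qquad W = \bH^\vee. \]
By Poincar\'e duality $W$ is a summand of $H^d(\bar X, V(c))$, and $z^\lambda$ projects to a class $z \in H^1(E, W)$. By \eqref{eq:HT} and the genericity of $\lambda$,
\[ (\bH \otimes_E \Cp)^\Gamma = H^e(X, \cV_w^\vee)_\fm. \]

Define $A_\eps$ in the same way as $A$, using $E[\eps]$-valued functions and the character $\lambda \cdot (1 + \eps \log \lambda)$. The map $\phi \mapsto \phi \cdot (1 + \eps \log f)$ makes $(A_\eps, I_\eps)$ a coefficient pair, which is an extension of $(A, I)$ by itself. Let $D_\eps$ be the dual of $A_\eps$, and let $\bH_\eps = H^d(\bar X, D_\eps(e))_\fm$. By Assumption \ref{ass:middle}, we have an exact sequence
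\begin{equation}\label{eq:ext}
0 \to \bH \to \bH_\eps \to \bH \to 0.
\end{equation}

\begin{lemma}\label{lem:sen}
The boundary map of \eqref{eq:ext} sends $\eta \in (\bH \otimes_E \Cp)^\Gamma$ to $\log \chi \cup \eta$.
\end{lemma}

\begin{proof}
Let $\Lambda = O[[y]]$, and let $D_\Lambda$ be the module of $\Lambda$-valued measures of weight $\lambda^{1 + p^2 y}$. Thus $(D_\Lambda/y^2)[1/p] = D_\eps$, with $\eps = p^2 y$. We use the long exact sequences for multiplication by $y - a$ on $D_\Lambda$, together with Proposition \ref{prop:moment}(i).

For $a = 0$, Nakayama's lemma shows that the modules $e_B H^j(\bar X, D_\Lambda(e))$ are finitely generated. It also shows that, after localising at $(\fm, y)$, they vanish for $j \ne d$ and have no $y$-torsion for $j = d$. Let $\mathbf{M}$ be the torsion-free quotient of $e_B H^d(\bar X, D_\Lambda(e))[1/p]$, a free $\Lambda[1/p]$-module. Then $\bH_\eps$ is a direct summand of $\mathbf{M}/y^2$. For all but finitely many positive integers $a$ divisible by $p$, the fibre $\mathbf{M}/(y - a)$ embeds in the classical cohomology of weight $(1 + p^2 a)\lambda$.

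Over the disc $|y| \le |p|$ this family has a Sen operator $\Theta$, compatible with specialisation \cite{Sen93, BC}. We normalise it to act by $1$ on $\Cp(1)$. By \eqref{eq:HT}, the identity
\[ \prod_{w'} \big(\Theta + s_{w'}(\lambda) + p^2 y\, m_{w'}(\lambda)\big) = 0 \]
holds at infinitely many points, hence everywhere. Consider the part of $\bH_\eps \otimes \Cp$ on which $\Theta$ is nilpotent. The factors with $w' \ne w$ are invertible there, so $\Theta = \eps$, because $m_w(\lambda) = -1$. After twisting by $\chi^{-\eps}$ this part has zero Sen operator, so it is spanned by its invariants \cite{Sen80}. Hence $\eta$ has a lift on which $\Gamma$ acts by $1 + \eps \log \chi$.
\end{proof}

\subsection{The main theorem}

The representation $W$ is de Rham. We write $\exp^* z$ for the component of the Bloch--Kato dual exponential belonging to the given embedding $E \subset \Cp$. Its image in $\operatorname{gr}^0 D_{\mathrm{dR}}(W)$ pairs with $(\bH \otimes_E \Cp)^\Gamma = \Hom_\Gamma(W, \Cp)$. By Kato's description of $\exp^*$ \cite[II.1.4]{Kat93}, this pairing is characterised by
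\begin{equation}\label{eq:kato}
\eta(z) = \pm \langle \exp^* z, \eta \rangle \log \chi \quad \text{in } H^1(E, \Cp).
\end{equation}
The transpose of $\beta$ is a map of vector bundles $\beta^\vee : \iota^* \cV_w^\vee \to \Omega^e_Y$.

\begin{theorem}\label{thm:main}
In the setting of \S\ref{sect:setup}, let $w$ be a wall, $\lambda$ a $w$-admissible weight, and $\fm$ an ordinary eigensystem satisfying Assumption \ref{ass:middle}. Then for all $r \ge 1$ and all $\eta \in H^e(X, \cV_w^\vee)_\fm$ we have
\[ \langle \exp^* z, \eta \rangle = \pm \int_Y \beta^\vee(\iota^* \eta). \]
\end{theorem}

\begin{proof}
The Hochschild--Serre spectral sequence gives
\[ H^{d+i}(X, D(e) \otimes W)_\fm = H^i(E, \bH \otimes W) = H^i(E, \End W). \]
Let $x$ be the class in degree $d$ which corresponds to the identity. Then $\tr_X(\bar x \cup z^\lambda) = \pm z$, so Proposition \ref{prop:moment}(ii) gives
\begin{equation}\label{eq:z}
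z = \pm \tr_Y f(\iota^* x).
\end{equation}

Regard $\eta$ as a map $W \to \Cp$, and let $\tilde\eta \in \mathbb{H}^d(\cD(A)(e))$ be the image of $x$ under this map. The image of $\tilde\eta$ in $H^d(X_{\Cp}, V^\vee \otimes \Oh(e))$ is $\eta$.

Let $\kappa \in H^1(E, \End W)$ be the class of \eqref{eq:ext}, and let $\delta$ denote the boundary maps attached to $A_\eps$. Then $\delta x = \pm \kappa \cup x$, as both sides correspond to $\pm\kappa$ under the isomorphism above. Applying $\eta$ and using Lemma \ref{lem:sen}, we find
\begin{equation}\label{eq:bock}
\delta \tilde\eta = \pm \log \chi \cup \tilde\eta.
\end{equation}

We can now compute in $H^1(\Gamma, \Cp)$:
\begin{align*}
\eta(z) &= \pm \{\tilde\eta, \alpha_f\} && \text{by \eqref{eq:z} and Proposition \ref{prop:pairing}(iii),} \\
&= \pm \{\tilde\eta, \delta\beta\} && \text{by Proposition \ref{prop:boundary},} \\
&= \pm \{\delta\tilde\eta, \beta\} && \text{by Proposition \ref{prop:pairing}(i),} \\
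&= \pm \log \chi \cup \{\tilde\eta, \beta\} && \text{by \eqref{eq:bock},} \\
&= \pm \log \chi \cdot \textstyle\int_Y \beta^\vee(\iota^* \eta) && \text{by Proposition \ref{prop:pairing}(i) and (ii).}
\end{align*}
Since $\log \chi \ne 0$ in this group, the theorem follows from \eqref{eq:kato}.
\end{proof}

\begin{remark}
As $r$ is arbitrary, the theorem covers the twists of $\lambda$ by all finite-order characters of $\fS$. These are Zariski-dense in $\operatorname{Spec} O[[\fS]]$. Note also that we have made no assumption on the splitting of $p$ in $k$.
\end{remark}

\begin{corollary}\label{cor:nontorsion}
Suppose that $\int_Y \beta^\vee(\iota^* \eta) \ne 0$ for some $\eta$ as in the theorem. Then $z \notin H^1_g(E, W)$. If moreover $H^0(k, W) = 0$, then $\xi$ is not $O[[\fS]]$-torsion. In that case the global cycle class $e_B' \iota_*(f)$ is non-zero for every admissible weight outside a proper closed subset of some component of weight space.
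\end{corollary}

\begin{proof}
The first assertion holds because $\exp^*$ vanishes on $H^1_g$.

Let $\Lambda$ now be the Iwasawa algebra of the image of $T_r$ in $\fS$, and localise at the prime given by $\lambda$ and $\fm$. We apply the spectral sequence of \cite[Theorem 2.6.2]{LRZ} and Nakayama's lemma. They show that the geometric Iwasawa cohomology is concentrated in degree $d$, where it is a flat $\Lambda$-module $\mathbf{W}$ with fibre $W$. So $\xi$ defines a class in $H^1(\mathbf{W})$, the cohomology being that of the Galois group of $k$ with restricted ramification.

For any $a \in \Lambda$, d\'evissage and Krull's intersection theorem give $H^0(\mathbf{W}/a) = 0$. Hence $H^1(\mathbf{W})$ is torsion-free. The class of $\xi$ in it is non-zero, because $z \neq 0$.

Finally, away from a proper closed subset of the component, all the Iwasawa cohomology modules are locally free and $\xi$ is non-zero in each fibre. There the same spectral sequence shows that the moment maps are injective, and \cite[Theorem 5.2.3]{LRZ} gives the last assertion.
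\end{proof}

\begin{remark}\label{rmk:earlier}
We describe how this relates to earlier work.
\begin{itemize}
\item For $e = 0$, the theorem is an analogue on Shimura curves of the reciprocity law for Heegner classes, due to Bertolini--Darmon--Prasanna \cite{BDP} and Castella--Hsieh \cite{CH}.

\item For $e = 1$ and triple products, it is an analogue of the laws of Darmon--Rotger \cite{DR} and Bertolini--Seveso--Venerucci \cite{BSV}. The latter also construct their family from an invariant vector in a space of functions, as in Proposition \ref{prop:moment}. All these proofs, like that of \cite{KLZ} for Eisenstein classes, compute a Bloch--Kato logarithm at admissible weights and then cross the wall using a $p$-adic $L$-function.

\item Kato's reciprocity law \cite{Kat04} computes a dual exponential directly. Colmez and Wang reinterpreted it using Lie algebra cohomology, and Burungale and Sangiovanni Vincentelli \cite{BuSV} have recently extended their method to theta classes. These calculations take place on modular curves and use $q$-expansions. We understand that a direct approach for triple products has been announced by Andreatta, Bertolini, Seveso and Venerucci. The idea of computing an extension class by a derivative in the weight goes back to Greenberg and Stevens \cite{GSt}.

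\item In arbitrary rank, reciprocity laws at $p$ are anticipated in \cite{LS} for $U(n) \times U(n+1)$, and in \cite{Gra} for the unitary Friedberg--Jacquet cycles of \cite{GS}. We know of no previous proof. The reciprocity laws of \cite{LTXZZ} and \cite{CZ} are of a different kind, being congruences at auxiliary primes.
\end{itemize}
\end{remark}

\section{Applications to \texorpdfstring{$U(n) \times U(n+1)$}{U(n) x U(n+1)}}

The hypotheses of \S\ref{sect:setup} hold, at suitable primes, for several families of groups over totally real fields $F \neq \QQ$. These include the orthogonal Gross--Prasad pairs and the Friedberg--Jacquet pairs of \cite{GS}. We work out the consequences for $L$-values in the unitary Gan--Gross--Prasad case.

\subsection{Walls and weights}

Let $F'/F$ be a CM extension. Let $\mathbb{V}_n \subset \mathbb{V}_{n+1}$ be Hermitian spaces of signatures $(n-1, 1)$ and $(n, 1)$ at one real place of $F$, and definite at the others. Take
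\[ \cH = \operatorname{Res}_{F/\QQ} U(\mathbb{V}_n) \ \subset\ \cG = \operatorname{Res}_{F/\QQ} \big(U(\mathbb{V}_n) \times U(\mathbb{V}_{n+1})\big), \]
so that $e = n-1$ and $c = n$. We suppose that $p$ is unramified in $F$, that the primes of $F$ above $p$ split in $F'$, and that $\mathbb{V}_n^\perp$ is unimodular at them. Then $S$ is trivial, and we take $T^0 = 1$.

At the indefinite place, identify the group with $\GL_n \times \GL_{n+1}$ so that $\mu = (1, 0, \dots, 0)$ on each factor. Write the corresponding factor of $V$ as $V_a^\vee \otimes V_b$, for highest weights $a = (a_1, \dots, a_n)$ and $b = (b_1, \dots, b_{n+1})$. Admissibility means that $b_1 \ge a_1 \ge b_2 \ge \dots \ge a_n \ge b_{n+1}$, at this place and at all the others.

The orbits $C_w$ are indexed by pairs $w = (i, j)$. The line fixed by $P_H$ first appears in step $i$ of the first flag, and in step $n + 2 - j$ of the second. We have
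\[ \ell(w) = n + i - j, \qquad s_w(\lambda) = b_j - a_i + i - j + 1. \]
For flags in general position, step $j$ of the first meets step $n+2-j$ of the second in a line. So the walls are the $n$ pairs $(j,j)$.

\begin{proposition}\label{prop:weights}
Suppose that $\lambda$ is admissible at the definite places, that $a$ and $b$ are strictly decreasing, and that for some $j$ we have
\[ a_j = b_j + 1, \qquad b_i \ge a_i \ \ (i \ne j), \qquad a_i > b_{i+1} \ \ (\text{all } i). \]
Then $\lambda$ is $(j,j)$-admissible, and Assumption \ref{ass:middle} holds.
\end{proposition}

\begin{proof}
The inequalities show that $s_{w'}(\lambda)$ vanishes only for $w' = (j,j)$. By Kostant's theorem and the branching law for $\GL_{n-1} \subset \GL_n$, the space $\Hom_{M_H}(\det \fr_H, V_{(j,j)})$ is non-zero if $(a_1, \dots, a_{j-1}, a_{j+1} - 1, \dots, a_n - 1)$ interlaces $(b_1, \dots, b_{j-1}, b_{j+1} - 1, \dots, b_{n+1} - 1)$. This follows from the hypotheses. The last assertion holds by regularity.
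\end{proof}

\subsection{Central \texorpdfstring{$L$}{L}-values}

Let $\lambda$ and $w = (j,j)$ be as in Proposition \ref{prop:weights}. Let $\Pi$ be an everywhere tempered cuspidal automorphic representation of $\cG$ with generic base change. We write $L(s, \Pi)$ for the Rankin--Selberg $L$-function of this base change, and we assume the following.

\begin{itemize}
\item $\Pi_\infty$ is the discrete series which contributes to $H^e(X, \cV_w^\vee)$.
\item $\Pi_p$ is unitarily induced from a character of $\bar B(\Qp)$ which is trivial on $T_r$. The $U$-invariant vector $\varphi_p$ supported on $\bar B(\Qp) U$ is then an eigenvector for $\cT$, and we assume that its eigenvalue is a unit.
\item $\Pi^p_{\mathrm f}$ has a non-zero $\cH(\mathbf{A}_{\mathrm f}^p)$-invariant functional.
\end{itemize}

Identify $M_G$ with the complexification of a maximal compact subgroup $K_\infty$, and let $\bar\fr_G \cong \fg/\fp_G$ be the antiholomorphic tangent space. The minimal $K_\infty$-type of $\Pi_\infty$ is
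\[ \Xi = H^0(\cF_w, \det \cN \otimes \cE_w), \]
and multiplication of sections gives a projection $\bigwedge^e \bar\fr_G \otimes V_w \to \Xi$. Each $K^p$-invariant vector $\varphi^p \in \Pi^p_{\mathrm f}$ thus gives a Dolbeault class $\eta_\varphi \in H^e(X, \cV_w^\vee)_\fm \otimes \mathbf{C}$, attached to $\varphi_p \otimes \varphi^p$; see \cite{Har90}.

Let $\varphi_\infty \in \Xi$ be the image of a generator of $\det \bar\fr_H \otimes \beta(\det \fr_H)$. It is $M_H$-invariant. By construction, $\int_Y \beta^\vee(\iota^* \eta_\varphi)$ is a non-zero constant times the period
\[ \mathcal{P}(\varphi) = \int_{\cH(\QQ) \backslash \cH(\mathbf{A})} \varphi(h)\, dh, \qquad \varphi = \varphi_\infty \otimes \varphi_p \otimes \varphi^p. \]

\begin{lemma}\label{lem:local}
The local integrals $\int \langle h \varphi_v, \varphi_v \rangle\, dh$ over $\cH(\QQ_v)$ are non-zero for $v = \infty$ and $v = p$.
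\end{lemma}

\begin{proof}
We first check that $\varphi_\infty \ne 0$. Since $Z_w$ lies in the open $H$-orbit, the map $\fh/\fp_H \to \cN$ is an isomorphism along $Z_w$. This map factors through $\fg/\fp_G$, so it is constant along $R_G$-orbits. Hence it is an isomorphism at each point of $\cF_w^\circ$. As $\beta$ does not vanish there either, we have $\varphi_\infty \neq 0$.

By Sun's theorem \cite{Sun}, a non-zero vector in the minimal $K_\infty$-type of a discrete series has strictly positive matrix coefficient on the non-compact part $\exp(\fp_0)$ of the Cartan decomposition. Since $\varphi_\infty$ is invariant under $K_\infty \cap \cH(\mathbf{R})$, the integrand at $\infty$ is everywhere positive. (Positivity is used similarly in \cite{Har14}.)

At $p$, restriction to the open orbit embeds $\Pi_p$ isometrically in $L^2(H(\Qp))$, and sends $\varphi_p$ to a multiple of the indicator function of $U_H$. The integral is therefore $\operatorname{vol}(U_H) \|\varphi_p\|^2$.
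\end{proof}

\begin{theorem}\label{thm:ggp}
For factorisable $\varphi^p$ we have
\[ \big| \langle \exp^* z, \eta_\varphi \rangle \big|^2 = C \cdot L(\tfrac12, \Pi) \prod_{v \nmid p\infty} \mathcal{I}_v(\varphi_v), \]
where $C \ne 0$ and the $\mathcal{I}_v$ are the normalised Ichino--Ikeda local integrals. In particular, $L(\tfrac12, \Pi) \ne 0$ if and only if $\langle \exp^* z, \eta_\varphi \rangle \ne 0$ for some $K^p$ and $\varphi^p$.

If $L(\tfrac12, \Pi) \ne 0$, then for such a $K^p$ the family of diagonal cycles $\xi$ is non-torsion, and the diagonal cycle classes are non-zero for a Zariski-dense set of admissible weights.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main}, the left-hand side is a non-zero multiple of $|\mathcal{P}(\varphi)|^2$. The Ichino--Ikeda formula, proved in \cite{BLZZ, BCZ}, expresses $|\mathcal{P}(\varphi)|^2$ as a non-zero constant times $L(\tfrac12, \Pi) \prod_v \mathcal{I}_v(\varphi_v)$. The factors at $p$ and $\infty$ are non-zero by Lemma \ref{lem:local}.

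At each other place, $\mathcal{I}_v$ is not identically zero, because $\Pi_v$ is tempered and has a non-zero invariant functional \cite{BP}. Almost all of these factors equal $1$. This proves the first two assertions. The last follows from Corollary \ref{cor:nontorsion}, since $W$ is pure of weight $-1$ and the admissible weights are Zariski-dense.
\end{proof}

\end{document}
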